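\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{On non-K\"ahler shrinking Ricci solitons in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct shrinking Ricci solitons on closed simply connected four-manifolds which are neither Einstein nor K\"ahler. Infinitely many of them have the same homeomorphism type.
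\end{abstract}

\maketitle

{\bf R\'esum\'e :} On construit, sur des vari\'et\'es ferm\'ees simplement connexes de dimension quatre, des solitons de Ricci contractants qui ne sont ni d'Einstein ni k\"ahl\'eriens.

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold, and let $\sigma_k(g)$ be the $k$th elementary symmetric function of its Schouten tensor. The $\sigma_k$-Yamabe problem asks for a conformal metric with constant $\sigma_k$. Ge and Wang \cite{GW} solved it for $k=2$ on manifolds of dimension greater than $8$ that are not locally conformally flat; see \cite{CGY2,STW} for other cases. Such problems form the conformal half of Yamabe's programme, whose aim is to find a best metric on $M$. When the conformal class also varies, the critical points of the Yamabe functional are the Einstein metrics. Replacing the Sobolev inequality behind this functional by the logarithmic one gives Perelman's entropy. Its critical points are, up to scale, the {\it shrinking Ricci solitons}
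\begin{equation}\label{sol}
\Ric(g)+\tfrac12L_Xg=g .
\end{equation}
They model singularities of the Ricci flow. By \cite{Pe}, on a closed manifold the vector field $X$ can be taken to be a gradient.

In dimensions two and three, closed solutions of \eqref{sol} have constant curvature \cite{Ha,Iv}. In dimension four, Koiso \cite{Ko} and Cao \cite{Cao1} found a non-Einstein solution on $\CP^2\#\overline{\CP}{}^2$, and Wang and Zhu \cite{WZ} found one on $\CP^2\#2\overline{\CP}{}^2$. Both are K\"ahler. We consider the following well-known question; see the survey \cite{Cao2}.

\medskip
\noindent{\it Problem.} Is every shrinking Ricci soliton on a closed simply connected four-manifold either Einstein or K\"ahler?
\medskip

Many new positive Einstein four-manifolds were recently found by Ozuch \cite{Oz}, Li--Sun \cite{LS}, Broder--Lafuente \cite{BL} and Chu--Stern \cite{CS}. To our knowledge, however, the two K\"ahler metrics above have remained the only non-Einstein examples. Our main result answers the question in the negative.

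\begin{thm}\label{main}
For every sufficiently large even integer $N$ there are a closed simply connected four-manifold $M_N$ with $b^+=b^-=5$ and a smooth gradient shrinking Ricci soliton $g_N$ on $M_N$ which is not Einstein, and is not K\"ahler for either orientation. With the normalization \eqref{sol}, $N^2\vol(g_N)$ tends to the volume of the Koiso--Cao soliton.
\end{thm}

By Freedman's theorem, $M_N$ is homeomorphic to $\#5(S^2\times S^2)$ or to $\#5(\CP^2\#\overline{\CP}{}^2)$. So one of these homeomorphism types carries infinitely many such solitons, no two of them homothetic. We do not determine the diffeomorphism type of $M_N$.

The proof is a gluing construction. We start from a collapsed orbifold which locally resembles the Koiso--Cao soliton, and replace its four singular points by Ricci-flat spaces. This step alone is obstructed. The obstruction was found by Biquard \cite{Bi} for Einstein metrics, and its form for solitons appears in work of Deruelle and Ozuch \cite{DO}. We cancel it by inserting a much smaller Kerr metric into each Ricci-flat space. The approximate solutions depend on a point of a box $\Pi_N\subset\R^{12}$, and come with twelve explicit tensors $k_i$. The first step is

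\begin{pro}\label{pro1}
For large $N$ and each point of $\Pi_N$ there are a smooth metric $g$ and a vector field $X$ on $M_N$ such that
\[2\Ric(g)+L_Xg-2N^{-2}g=\sum_i\tau_ik_i ,\]
and the map $\tau:\Pi_N\to\R^{12}$ is continuous.
\end{pro}

The main difficulty here is that the Ricci-flat spaces themselves degenerate as $N\to\infty$. The second step is

\begin{pro}\label{pro2}
For large $N$ the map $\tau$ has a zero.
\end{pro}

Gluing hyperk\"ahler pieces with both orientations was studied by Brendle and Kapouleas \cite{BK}. Small black holes were glued into static Einstein metrics by LeFloch and Rozoy \cite{LR}; see also \cite{Oz} for static metrics with many horizons.

As a by-product, the new solitons lie in conformal classes where the $\sigma_2$-Yamabe problem is solvable.

\begin{cor}\label{cor}
For large $N$ we have $\int_{M_N}\sigma_2(g_N)>0$, and $g_N$ is conformal to a metric with positive scalar curvature and constant positive $\sigma_2$.
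\end{cor}

Section 2 describes the three models. Section 3 treats the linearized equation on the Koiso--Cao and Kerr metrics, and Section 4 treats it on the degenerating Ricci-flat spaces. Proposition \ref{pro1} is proved in Section 5, and the remaining statements in Section 6.

\section{Three models and ideas of proof}

We write $\delta^*X=\frac12L_Xg$, $Bh=\dv h-\frac12\n\tr h$ and $P=\n^*\n-2\mathring R$, where $(\mathring Rh)_{ij}=R_{ikjl}h^{kl}$. A tensor is TT if its trace and divergence vanish. On a Ricci-flat manifold,
\[\Ric'=\tfrac12P+\delta^*B,\quad P\delta^*=\delta^*\n^*\n,\quad \dv P=\n^*\n\dv,\quad \tr P=\n^*\n\tr .\]
Hence, if $o$ is TT and $Po=0$, then
\begin{equation}\label{green}
\int_{\mathcal U}\langle\Ric'(H)+\delta^*X,o\rangle=\int_{\partial\mathcal U}\tfrac12\langle H,\n_\nu o\rangle-\tfrac12\langle\n_\nu H,o\rangle+o(BH+X,\nu).
\end{equation}

Throughout, $N$ is a large even integer, $\e=N^{-2}$ and $\beta=1/100$. Constants $C$ do not depend on $N$ or on the parameters. We write
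\[A\lesssim A'\quad\text{if}\quad A\le C(\log N)^CA',\]
and $A\approx A'$ if this holds in both directions. Flat metrics are denoted by $g_E$. All asymptotic expansions may be differentiated. We fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

\subsection*{The Koiso--Cao soliton and nearby orbifolds}
On $Y=\CP^2\#\overline{\CP}{}^2$ the soliton of \cite{Ko,Cao1} is
\[g_Y=\frac{d\mu^2}{\Theta}+\Theta\,\eta_0^2+\frac\mu2\,g_{S^2},\qquad X=\n F,\quad F=c\mu,\quad 1\le\mu\le3 .\]
Here $\eta_0$ is the Hopf connection, and $\Theta(\mu)>0$ on $(1,3)$ solves
\begin{equation}\label{KC}
(\mu\Theta)'/\mu-c\,\Theta=4-2\mu,\qquad \Theta(1)=\Theta(3)=0 .
\end{equation}
The constant $c$ is the unique root of $\int_1^3\mu(\mu-2)e^{-c\mu}d\mu$, that is, of $\int_0^1(t^2\cosh ct-2t\sinh ct)\,dt$. The last integral is positive at $c=0$. It is negative at $c=2/3$, since $\tanh(2t/3)>t/2$ on $(0,1]$. Thus
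\begin{equation}\label{c}
0<c<2/3 .
\end{equation}

The metric is toric. Its polygon is $\{L_i\ge0\}$, where $L_i=1+\langle\cdot,\bar v_i\rangle$ and $\bar v_1,\dots,\bar v_4$ are $(0,1),(1,1),(1,0),(-1,-1)$. The edges $L_2=0$ and $L_4=0$ are $\mu=1$ and $\mu=3$. In action-angle coordinates, $g_Y$ has the symplectic potential $\frac12\sum L_i\log L_i+u_0$, with $u_0$ smooth near the closed polygon \cite{Ab}. Consider the primitive vectors
\[v_1=(2,N-1),\quad v_2=(N+1,N-1),\quad v_3=(N+1,-2),\quad v_4=-v_2 .\]
Replace $\bar v_i$ by $v_i/N$, keep $u_0$, and take the angles in $T^2=\R^2/\frac{2\pi}N\Z^2$. By \cite{Ab} this defines a metric on a toric orbifold $Y_N$, singular only at its four vertices. In the uniformizing charts $\C^2/\Gamma$ given by $|z_1|^2=2L_i$, $|z_2|^2=2L_j$, these metrics converge smoothly to $g_Y$, while $\Gamma$ becomes dense in the torus. Reversing the angles is an isometry $\iota$.

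At the two vertices on $L_4=0$ we replace $z_2$ by $\bar z_2$. Then in all four charts $v_2$ rotates $z_2$, and $v_1$ or $v_3$ rotates $z_1$. Put $n=N-1$ in the first case and $n=N+1$ in the second. The standard basis of $\Z^2$ satisfies, respectively,
\[ne_1=v_2-v_1,\ \ ne_2=v_1-2e_1;\qquad ne_2=v_2-v_3,\ \ ne_1=v_3+2e_2 .\]
Let $S(\theta)(z_1,z_2)=(e^{-i\theta}z_1,e^{i\theta}z_2)$ and $\mathcal R(z_1,z_2)=(e^{2\pi i/n}z_1,z_2)$. Then $\Gamma$ has order $n^2$ and is generated by
\[S(2\pi/n)\quad\text{and}\quad\gamma=\mathcal R\circ S(\mp4\pi/n^2).\]

Let $J$ be the complex structure of such a chart at the vertex. Let $\bar K$ be the mean of the sectional curvature of $\nu\wedge J\nu$ over unit vectors $\nu$, and put
\begin{equation}\label{kappa}
\kappa=\tfrac16\Scal-\bar K+\tfrac14\dv X .
\end{equation}
The number $\frac16\Scal-\bar K$ is the mean eigenvalue of the curvature operator on the $J$-anti-invariant two-forms. We evaluate $\kappa$ for $g_Y$. At $\mu=1$, $J$ is the K\"ahler structure, so this eigenvalue is zero, and $\Delta F=2c$. At $\mu=3$ the orientation is reversed. The eigenvalue is then twice the sectional curvature $-\Theta'/4\mu=1/6$ of a plane spanned by a tangent and a normal vector of $\{\mu=3\}$, and $\Delta F=-2c$. By \eqref{c},
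\begin{equation}\label{pos}
\kappa=\frac c2>0\ \text{ at }\mu=1,\qquad \kappa=\frac13-\frac c2>0\ \text{ at }\mu=3 .
\end{equation}
Put $c_0=4(2-\sqrt3)$ and $b_0=c_0/\kappa$. The box $\Pi_N$ consists of three parameters for each vertex:
\[b_0/2\le b\le2b_0,\qquad |z|\le b_0/2,\qquad |\lambda|\le N^\beta .\]

\subsection*{The ring spaces}
For $j\in\Z_n$ let $p_j=b(\cos\frac{2\pi j}n,\sin\frac{2\pi j}n,0)$, and set
\[V_j=\frac1{2n|x-p_j|},\qquad V=\sum_jV_j,\qquad d(x)=\min_j|x-p_j| .\]
Let $Z$ be the Gibbons--Hawking space \cite{GH}, with metric
\[g_Z=V\,dx^2+V^{-1}\eta^2,\qquad d\eta=-*dV ,\]
where the Killing field $\xi$ along the fibres has $\eta(\xi)=1$ and period $2\pi/n$. It is smooth, simply connected and hyperk\"ahler, and its Euler characteristic is $n$.

The potential $1/2|x|$ gives the flat quotient of $\C^2$ by $S(2\pi/n)$. There $x^1+ix^2=z_1z_2$, $x^3=\frac12(|z_1|^2-|z_2|^2)$, and the radius is $r=\sqrt{2|x|}$. Since $V=1/2|x|+O(|x|^{-3})$, the radial gauge identifies the two ends so that $g_Z=g_E+O(r^{-4})$, uniformly in $n$. The maps $\mathcal R$, $\gamma$ and $\iota$ extend to isometries of $Z$, and $\mathcal R$ fixes the fibres over the $x^3$-axis pointwise. As $n$ is odd, $\gamma$ generates a free $\Z_n$-action. The quotient $\bar Z$ is asymptotic to $\C^2/\Gamma$; such quotients were studied in \cite{Su}.

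For $a\in\R^3$ let $\omega(a)=\eta\wedge a+V{*a}$ and $\bar\omega(a)=\eta\wedge a-V{*a}$. The forms $\omega(e_i)$ are parallel, with complex structures $J_i$, and $J_3$ is asymptotic to $\pm J$. The forms $\bar\omega(a)$ are anti-self-dual. Let $T(v,a)$ be the trace-free symmetric tensor obtained by composing $\omega(v)$ and $\bar\omega(a)$. We choose its sign so that its value on $e_0=\xi/|\xi|$ is $v\cdot a$. In an orthonormal frame its horizontal part is then $v\otimes a+a\otimes v-(v\cdot a)I$. From now on $D$, $\curl$ and $\dv_E$ are the flat operators of $\R^3$. For $a=a(x)$,
\begin{equation}\label{dom}
|d\bar\omega(a)|^2=V^{-1}\big(|\curl a|^2+(\dv_Ea+2a\cdot D\log V)^2\big).
\end{equation}
Every trace-free symmetric tensor is a sum of compositions of $\omega(e_i)$ with anti-self-dual forms $\Omega_i$. The operator $P$ acts as the Hodge Laplacian on each $\Omega_i$, and the tensor is TT if the $\Omega_i$ are closed. Hence the smooth tensor
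\[o=\sum_iT\Big(e_i,D\Big(\sum_jp_j^iV_j/V\Big)\Big)\]
is TT and satisfies $Po=0$. It corresponds to varying $b$.

For $i=1,2$ we have $\sum_jp_j^iV_j/V=b^2x^i/2|x|^2+O(|x|^{-2})$. On the flat cone, $|x|^2T(e_i,D(x^i/|x|^2))$ is a trace-free involution which commutes with $J_i$ and equals $-1$ on $\partial_r$. Therefore
\begin{equation}\label{oinf}
o=4b^2r^{-4}\big((Jdr)^2-dr^2\big)+O(r^{-6}).
\end{equation}
At the point $q=(0,0,z)$ one computes directly
\begin{equation}\label{oq}
V(q)^{-1}=2\sqrt{b^2+z^2},\qquad o(e_0,e_0)=\frac{b^2}{b^2+z^2}.
\end{equation}

The fibre over $q$ projects to a circle $\mathcal C\subset\bar Z$ of length
\begin{equation}\label{ell}
\ell=2\pi V(q)^{-1/2}n^{-2}.
\end{equation}
In Fermi coordinates $(\mathsf t,y)$, a tube of fixed radius around $\mathcal C$ is the quotient of $\R\times B^3$ by a screw motion. It translates $\mathsf t$ by $\ell$ and rotates $y$ about the $y^3$-axis by an angle $\psi$. This motion comes from $\gamma^{(n\pm1)/2}$, so $\psi=\pi+O(1/n)$. By symmetry the curvature vector of $\mathcal C$ points along the axis. With $\rho=|y|$,
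\begin{equation}\label{fermi}
g_Z=g_E+H_Z,\qquad H_Z=2\alpha y^3\,d\mathsf t^2+O(\rho^2).
\end{equation}
Here $\alpha=\partial_{y^3}\log V^{-1/2}(q)$ is independent of $n$ and has the sign of $z$.

\subsection*{The Kerr metric}
With $\Sigma=\mathsf r^2-a^2\cos^2\vartheta$ and $\mathsf D=\mathsf r^2-2m\mathsf r-a^2$, let
\[g_K=\Sigma\Big(\frac{d\mathsf r^2}{\mathsf D}+d\vartheta^2\Big)+\frac{\mathsf D}\Sigma(d\mathsf t+a\sin^2\vartheta\,d\varphi)^2+\frac{\sin^2\vartheta}\Sigma\big((\mathsf r^2-a^2)d\varphi-a\,d\mathsf t\big)^2 .\]
This is a complete Ricci-flat metric on $\R^2\times S^2$ if $(\mathsf t,\varphi)$ is taken modulo $(0,2\pi)$ and $(\ell,\psi)$, where
\[\ell=4\pi m\Big(1+\frac m{\sqrt{m^2+a^2}}\Big),\qquad\psi=\frac{2\pi a}{\sqrt{m^2+a^2}} .\]
We choose $m$ and $a$ to match the values of $\ell$ and $\psi$ found above. Then $m$ is comparable to $\e$, and $8\pi m/\ell\to c_0$. Let $y\in\R^3$ have polar coordinates $(\rho,\vartheta,\varphi)$ with $\rho=\mathsf r-m$. The function $y^3$ is smooth and harmonic, and
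\begin{equation}\label{kerr}
g_K=g_E+\frac{2m}\rho(dy^2-d\mathsf t^2)+O(m^2/\rho^2).
\end{equation}
The tensor $o_K=\n^2y^3=O(m/\rho^2)$ is TT and satisfies $Po_K=0$. We also use that $W^\pm$ has eigenvalues $(2,-1,-1)\,m\,x_\pm^{-3}$, where $x_\pm=\mathsf r\mp a\cos\vartheta$, and that $x_\pm^{-2}g_K$ is K\"ahler; see \cite{BG}.

\subsection*{Ideas of proof}
We enlarge $Y_N$ by the factor $N$ and replace each vertex by $\bar Z$. The obstruction to solving the soliton equation is then proportional to $-\kappa b^2$. Replacing a tube around $\mathcal C$ by the Kerr metric adds a term $c_0b$ when $z=0$. By \eqref{pos} the two terms cancel at the positive radius $b=b_0$. The vectors $v_i$ are chosen so that each $\bar Z$ contains only one of the points $p_j$, and so that $\psi$ stays away from zero. This leaves three parameters at each vertex. The third, $\lambda$, corrects the gauge.

\section{Nondegeneracy of the Koiso--Cao and Kerr metrics}

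On $Y$ put $P_F=P+\n_{\n F}$ and $\dv_Fh=e^F\dv(e^{-F}h)$. A tensor on $Y$ or $Y_N$ is called {\it toric} if it is invariant under $T^2$ and $\iota$.

\begin{lem}\label{lemKC}
A toric symmetric tensor $h$ on $Y$ with $P_Fh=0$ and $\dv_Fh=0$ vanishes.
\end{lem}

\begin{proof}
The operator $P_F$ preserves the Hermitian and anti-Hermitian parts of $h$. For the anti-Hermitian part we use a standard Weitzenb\"ock argument; compare \cite{HM}. Let $A$ be the $(0,2)$-part of $h$, regarded as a $T^{1,0}$-valued $(0,1)$-form. Integration by parts with weight $e^{-F}$, together with $\Ric+\n^2F=g$, gives
\begin{gather*}
\|\bar\partial A\|^2+\|\bar\partial^*_FA\|^2=\|\n^{0,1}A\|^2+\|A\|^2-\langle\mathring RA,A\rangle,\\
\|\n^{1,0}A\|^2=\|\n^{0,1}A\|^2+2\|A\|^2 .
\end{gather*}
The second identity uses $L_{J\n F}A=0$. So the first line equals $\frac12\langle P_FA,A\rangle=0$. Since $H^1(Y,T^{1,0})=0$, we get $A=0$.

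Thus $h$ corresponds to a real $(1,1)$-form $\phi$. Let $\Delta_H$ be the Hodge Laplacian. The hypotheses say that $\phi'=e^{-F}{*\phi}$ is closed and that $(\Delta_H+L_{\n F})\phi=2\phi$. The latter is equivalent to $(\Delta_H-L_{\n F})\phi'=2\phi'$. Hence $\phi'$ is exact, and $\phi'=dd^cu$ for a $T^2$-invariant function $u$. As $\n F$ is holomorphic, after adding a constant to $u$ we have
\[-\Delta u-\langle\n F,\n u\rangle=2u .\]
Expand $u$ in spherical harmonics on $S^2$. In degree $l$ the operator on the left is
\[\mathsf L_ly=-\Theta y''-(4-2\mu+2c\Theta)y'+2l(l+1)y/\mu .\]
We show that $2$ is never an eigenvalue. For $l\ge2$ the potential is at least $4$.

Let $l=0$, and let $y$ have eigenvalue $\Lambda>0$. Then $\tilde y=\mu^{1/2}e^{c\mu/2}\Theta y'$ vanishes at both ends and solves
\[-\tilde y''+Q_+\tilde y=\Lambda\tilde y/\Theta,\qquad Q_\pm=\tfrac14(\mu^{-1}\pm c)^2+\tfrac12\mu^{-2}.\]
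By \eqref{KC}, the positive function $\mu^{1/2}e^{-c\mu/2}\Theta$ solves the same equation with $Q_-$ and $2$ in place of $Q_+$ and $\Lambda$. Since $Q_+>Q_-$, Sturm comparison gives $\Lambda>2$.

For $l=1$ we have $\mathsf L_1\mu=2\mu-2c\Theta$, so the first eigenvalue is less than $2$. The second exceeds the second eigenvalue of $\mathsf L_0$, and so exceeds $2$. Thus $u=0$.
\end{proof}

Let $\mathcal K$ be the kernel of $P_F$ on toric tensors. By Lemma \ref{lemKC} there are toric vector fields $Z_j$, compactly supported in the set of free orbits, such that the functionals $\int\langle\delta^*Z_j,\cdot\rangle e^{-F}$ form a basis of $\mathcal K^*$. Call these functionals $l_j$. The operator
\[\mathcal Ph=P_Fh+2\sum_jl_j(h)\,\delta^*Z_j\]
is injective on toric tensors. Indeed, if $\mathcal Ph=0$, then pairing with $\mathcal K$ gives $l_j(h)=0$ for all $j$. Hence $h\in\mathcal K$, and then $h=0$. We transfer $Z_j$ and $l_j$ to $Y_N$ by the action-angle coordinates, taking mean values over the angles in $l_j$.

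\begin{lem}\label{lemorb}
For large $N$ there is a toric solution $(\bar g_N,X_N)$ of \eqref{sol} on $Y_N$. These solutions converge smoothly in the uniformizing charts to $(g_Y,\n F)$.
\end{lem}

\begin{proof}
Let $g$ be the metric on $Y_N$ from Section 2, and let $X$ be the gradient of the affine function $F$ on the polygon. Consider, for toric $h$,
\[\Ric(g+h)+\delta^*_{g+h}\Big(X-B_gh+\sum l_j(h)Z_j\Big)-(g+h).\]
Its value at $h=0$ tends to zero. Twice its linearization has index zero and converges to $\mathcal P$ in the charts. The inverses exist and are uniformly bounded from $C^{0,1/2}$ to $C^{2,1/2}$. Otherwise Schauder estimates would produce a nonzero toric element of $\ker\mathcal P$ in the limit. The inverse function theorem and elliptic regularity finish the proof.
\end{proof}

The next lemma is a form of the infinitesimal rigidity theorem of Andersson and Araneda \cite{AA}, which builds on \cite{BGL}. We need the exact kernel under weak decay, so we give a proof. It uses the method of Derdzi\'nski \cite{De} and LeBrun \cite{Le}.

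\begin{lem}\label{lemK}
On the Kerr metric with $m=1$ and $\psi=\pi$, every solution of $Ph=0$ with $h=O(\rho^{-\beta})$ is a multiple of $o_K$.
\end{lem}

\begin{proof}
{\it Step 1: decay.} Elliptic estimates on local covers give $\n^kh=O(\rho^{-\beta-k})$. By the maximum principle $h$ is TT. The field $\xi=\partial_{\mathsf t}$ generates a circle action; let $\bar h$ be the average of $h$. Since $L_\xi^kh=O(\rho^{-k})$ for all $k$, the difference $h-\bar h$ decays faster than any power.

The flat Laplacian of the Cartesian components of $\bar h$ is $O(\rho^{-3-\beta})$. So $\bar h=O(\rho^{-1})$, and repeating the argument gives $\bar h=A/\rho+O(\rho^{-3/2})$ with $A$ constant. The divergence condition gives $A(\partial_{y^i},\cdot)=0$, and the trace condition then gives $A=0$. Thus $h=O(\rho^{-3/2})$.

{\it Step 2: the deformation is conformally K\"ahler.} We compute with $g=g_K+th$ modulo $t^2$, and denote $t$-derivatives by a dot. Fix an orientation, and define $x$ so that the top eigenvalue of $W^+$ is $2x^{-3}$. With respect to $\hat g=x^{-2}g$, the tensor $\mathcal W=\frac12xW^+_{\hat g}$ has top eigenvalue $1$. By the Bianchi identity it is divergence free, and it satisfies \cite[\S2]{Le}
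\[\n^*\n\mathcal W+\tfrac12\Scal\,\mathcal W-6W^+\circ\mathcal W+2\langle W^+,\mathcal W\rangle I=0 .\]
Write $\mathcal W=\frac32\pi_\omega-\frac12I+t\Psi$. Here $\pi_\omega$ is the projection on the top eigenform $\omega$, with $|\omega|^2=2$, and $\Psi$ is a trace-free endomorphism of $\omega^\perp$. Project the equation on such endomorphisms. The contribution of $\pi_\omega$ is quadratic in $\n\omega=O(t)$, so on the K\"ahler background
\[\n^*\n\Psi+\tfrac32\Scal\,\Psi=0,\qquad\Scal>0 .\]
By Step 1, $|\Psi|=O(\rho^{-1/2})$, and so $\Psi=0$. Now $\omega\otimes\omega$ is divergence free. The $\omega^\perp$-component of this equation says that $\n\omega=0$. Hence $\hat g$ is K\"ahler, with a complex structure $J$.

Since $x^2\hat g$ is Einstein, the $\hat g$-Hessian of $1/x$ is $J$-invariant. So $\xi'=J\n^gx$ is a Killing field of $\hat g$ and of $g$. At $t=0$ it equals $\xi$, for a suitable sign of $J$. Thus $2\delta^*\dot\xi'=-L_\xi h$ is TT, which implies $\n^*\n\dot\xi'=0$. As $\dot\xi'=O(\rho^{-1/2})$, we conclude that $\xi'=\xi$ and $L_\xi h=0$.

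{\it Step 3: the deformation is locally trivial.} Step 2 applies to both orientations and gives $x_\pm$ and $J_\pm$. The form $d\xi^\flat$ has type $(1,1)$ for both complex structures, and its self-dual and anti-self-dual parts are closed. They are therefore constant multiples of the two K\"ahler forms. In terms of $g$,
\[\n x_\pm=-J_\pm\xi,\qquad\n\xi=c_+x_+^{-2}J_++c_-x_-^{-2}J_- .\]
The constants $c_\pm$ are nonzero. The $t$-derivatives of $\n\xi$ and of $x_\pm^{-2}J_\pm$ are $O(\rho^{-5/2})$, so $\dot c_\pm=0$. Moreover $\n J_\pm$ is a universal expression in $J_\pm$ and $dx_\pm/x_\pm$, and the curvature is a universal expression in $x_\pm$ and $J_\pm$.

Let $p$ be a zero of $\xi$. The endomorphism $\n\xi(p)$ does not depend on the metric, so $\dot x_\pm(p)=0$. Choose an orthonormal frame at $p$ in which $J_\pm$ are standard. Along geodesics from $p$, the equations above form a closed system of ordinary differential equations for $(x_\pm,J_\pm,\xi)$. Neither the system nor the initial values depend on $t$. By the Jacobi equation, the metric in normal coordinates does not depend on $t$ either. So $h=\delta^*X$ near $p$.

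{\it Step 4: the vector field.} The equation $\delta^*X=h$ prolongs to the linear system $\n^2X=\Rm*X+\n h$. The metric and $h$ are analytic and $\R^2\times S^2$ is simply connected, so $X$ extends globally. By averaging we may assume that it is $\xi$-invariant. In Cartesian components,
\[|\partial^2X|\le C(\rho^{-5/2}+\rho^{-2}|\partial X|+\rho^{-3}|X|).\]
By Gronwall's inequality $\partial X$ is bounded, and then $\partial X=A'+O(1/\rho)$ for a constant skew matrix $A'$. This matrix annihilates $\partial_{\mathsf t}$ and commutes with the rotation by $\psi=\pi$. After subtracting a multiple of $\partial_\varphi$ we may therefore assume $A'=0$. The inequality now gives $\partial X=O(\rho^{-3/2})$. So $X$ tends to a constant vector, which is fixed by the rotation. Thus $X-a_1\xi-a_2\n y^3\to0$ for some $a_1,a_2$. This field is harmonic because $h$ is TT. Hence it vanishes, and $h=a_2o_K$.
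\end{proof}

\section{Uniform estimates on the ring spaces}

By the {\it ring} we mean the circle through the points $p_j$. In a fixed neighbourhood of it,
\begin{equation}\label{V}
C^{-1}\le V\lesssim1+\frac1{nd},\qquad|D^kV|\le\frac{C_kV}{d^k},\qquad|DV^{-1}|\le\frac C{d+1/n}.
\end{equation}
Let $s$ be a function on $\bar Z$ comparable to $d+1/n$ near the ring, to $\rho$ near $\mathcal C$, to $r$ for large $r$, and to $1$ elsewhere. Then $|\n^k\Rm|\lesssim s^{-2-k}$. For $d\ge1/(n\log n)$ this follows from \eqref{V}. On the remaining sets, the metrics $n^2(\log n)g_Z$ converge smoothly to a piece of a Taub--NUT metric.

Elliptic estimates at a point $x$ are applied on a ball $B_x$ in a local cover. Its radius is a small multiple of $s$, divided near the ring by a fixed power of $\log N$. They thus hold at scale $s$ with at most logarithmic losses, and without loss away from the ring. Put
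\[\mathcal U=\{\rho\ge N^{-1},\ r\le2N^{1/2}\}\subset\bar Z,\qquad \bar w=|x-q|^{-1/2},\]
\[(u,v)=n^2\int_{\bar Z}\langle u,v\rangle,\qquad\|f\|_*=\sup s^2|f|/\bar w .\]
On invariant functions the measure in $(\cdot,\cdot)$ is $2\pi V\,dx$. On $\mathcal U$ the fibres have length at most $Cs$. The image of $B_x$ has measure $\approx s^2$ near the ring, $\approx s^3$ near $\mathcal C$ and $\approx s^4$ for large $r$. Hence
\begin{equation}\label{mean}
\text{mean of }|u|^2\text{ on }B_x\lesssim(\bar w/s)^2(u,u)\quad(x\in\mathcal U),\qquad n^2\int_{\mathcal U}(\bar w/s)^2\lesssim1 .
\end{equation}

Fix a small $c_1>0$, so that $|DV|$ is comparable to $n$ where $c_1\le nd\le2c_1$. Let $\zeta_1\ge0$ be a bump function supported in $[c_1,2c_1]$. Near $p_j$ define
\[k_1=n\zeta_1(nd)\,T(p_j/b,DV^{-1}),\qquad k_2=n\zeta_1(nd)\,T(e_3,DV^{-1}).\]
These tensors descend to $\bar Z$. They are $\iota$-invariant and pointwise orthogonal, and $\|k_i\|_*\approx1$, $(k_i,k_i)\approx n^2$, $(Pk_i,k_i)\lesssim n^4$.

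We also need the behaviour of $o$ near the ring. For $u=\frac1n\sum|x-p_j|$ we have $\sum p_jV_j/V=x-Du/2V$ and $|D^2u|\le CV$. So at points near the ring whose nearest centre is $p_j$,
\begin{equation}\label{oring}
\big|o+\tfrac12T(u_j,DV^{-1})\big|\lesssim1,\qquad u_j=\frac1n\sum_{k\ne j}\frac{p_j-p_k}{|p_j-p_k|}.
\end{equation}
The vector $u_j$ is parallel to $p_j$, and its length tends to $2/\pi$. In particular $|o|\lesssim1/s$ there, $|(o,k_1)|\approx n$, and $(o,k_2)=0$.

\begin{lem}\label{lemZ}
Let $h\in C^{2,1/2}$ be $\iota$-invariant and supported in $\mathcal U$. Assume
\[Ph=f+\tau_1k_1+\tau_2k_2,\qquad(h,k_1)=0,\]
and put $\E=(Ph,h)^{1/2}+\|f\|_*$. Then $|(h,k_2)|\lesssim n\E$. If also $(h,k_2)=0$, then
\[\sup|h|/\bar w+|\tau_1|+|\tau_2|\lesssim\|f\|_* .\]
\end{lem}

\begin{proof}
We work on $Z$. The quantity $(Ph,h)$ is a positive combination of the squared norms of $\n\tr h$ and $d\Omega_i$. Pairing the equation with $k_i$ and applying the Cauchy--Schwarz inequality to this form gives $|\tau_i|\lesssim\E$.

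{\it Step 1: the trace and the oscillating part.} On invariant functions the Laplacian is $V^{-1}$ times the flat one. By the maximum principle, $|\tr h|$ is bounded by the Newtonian potential of $C\|f\|_*V\bar ws^{-2}$. Hence $|\tr h|\lesssim\E\bar w$.

Let $\Omega$ be the part of $\Omega_i$ with mean zero along the fibres. Then $\Omega=L_\xi\Omega'$, where the $L^2$ norms of $\Omega'$ and $d\Omega'$ on each fibre are at most $1/n$ times those of $\Omega$ and $d\Omega$. With $\zeta=(1+|x|^2)^{-1/2}$, Cartan's formula gives
\[\int\zeta|\Omega|^2=-\int\zeta\,\Omega\wedge(d\,i_\xi\Omega'+i_\xi d\Omega')\le\frac Cn\int|\xi|\big(\zeta|d\Omega|+|d\zeta||\Omega|\big)|\Omega| .\]
Since $|\xi||d\zeta|\le C\zeta$ and $\zeta|\xi|^2\le C$, we obtain $n^2\int\zeta|\Omega|^2\le C\int|d\Omega|^2$. On $\mathcal U$ we have $s^{-2}\le Cn^2\zeta$. So \eqref{mean} and local estimates give $|\Omega|\lesssim\E\bar w$.

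{\it Step 2: potentials for the invariant part.} The rest of $h$ is $h_0=\sum T(e_i,a^i)$, with bounded, compactly supported vector fields $a^i$ on $\R^3$. The Hodge Laplacian of $d\bar\omega(a^i)$ is the differential of a form of size $\lesssim\E\bar ws^{-2}$. So \eqref{mean} and local $W^{1,p}$ estimates give $|d\bar\omega(a^i)|\lesssim\E\bar w/s$. Put $\mathsf e^i=\dv_Ea^i+2a^i\cdot D\log V$ and $d_*=\min(d,|x-q|)$. By \eqref{dom},
\[|\curl a^i|+|\mathsf e^i|\lesssim\E V^{1/2}\bar w/s\lesssim\E\bar w/d_* .\]

Write $a^i=\tilde a^i+D\phi^i$ with $\dv_E\tilde a^i=0$, both terms decaying. Then $|\tilde a^i|$ is bounded by the convolution of $|\curl a^i|$ with $C|x|^{-2}$. Near the ring, $\int_{B_t}d^{-1}\le Ct^2$ for every ball of radius $t$. So each of the $O(\log n)$ dyadic shells of radius between $1/n$ and $1$ contributes $\lesssim\E$. On smaller shells we use $V^{1/2}/s\lesssim(n/d)^{1/2}$. Near $q$ and at infinity we use that $|x|^{-3/2}*|x|^{-2}=C|x|^{-1/2}$. Altogether $|\tilde a^i|\lesssim\E\bar w$, and $\phi^i$ is Lipschitz.

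The function $G^i=V\phi^i-\sum_j\phi^i(p_j)V_j$ is bounded and tends to zero at infinity. Its flat Laplacian is $V\mathsf e^i-2\tilde a^i\cdot DV$, which has size $\lesssim\E V\bar w/d_*$. Near the ring $V/d\lesssim1/d+1/nd^2$, and the same convolution estimate gives $|DG^i|\lesssim\E V\bar w$. Away from the ring it follows that $|D(G^i/V)|\lesssim\E\bar w$. Let $G_j\in\R^3$ be the mean of $G=(G^i)$ on the sphere $|x-p_j|=c_1/n$. Then $|G_j|\lesssim\E$. At points near the ring whose nearest centre is $p_j$, integration along rays from $p_j$ and \eqref{V} give
\begin{equation}\label{G}
\big|D(G^i/V)-G_j^i\,DV^{-1}\big|\lesssim\E\,\mathsf l,\qquad\mathsf l=1+\log_+(1/nd).
\end{equation}

{\it Step 3: the orthogonality conditions.} The vector fields $\phi=(\phi^i)$ and $G$ are equivariant under the rotation by $2\pi/n$ and the reflection $x^2\mapsto-x^2$. Hence $\phi(p_j)=t\,p_j+t'e_3$ for some $t,t'$, and $G_j$ lies in the span of $p_j$ and $e_3$. Consequently
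\[h_0=t\,o+\sum_iT\big(e_i,\tilde a^i+D(G^i/V)\big).\]
Put $\mathsf v_j=G_j-\frac t2u_j$. By \eqref{oring} and \eqref{G}, near the ring
\[|h_0-T(\mathsf v_j,DV^{-1})|\lesssim(\E+|t|)\,\mathsf l .\]
The condition $(h,k_1)=0$ gives $n|\mathsf v_j\cdot p_j|\lesssim\E+|t|$. Since $|G_j|\lesssim\E$ and $|u_j|\to2/\pi$, we get $|t|\lesssim\E+|t|/n$, and so $|t|\lesssim\E$. Then $|\mathsf v_j|\lesssim\E$, which proves $|(h,k_2)|\lesssim n\E$.

If $(h,k_2)=0$, then even $n|\mathsf v_j|\lesssim\E$. By \eqref{V}, $|h_0|\lesssim\E\bar w\,\mathsf l$, and a local estimate removes the factor $\mathsf l$. So $|h|\lesssim\E\bar w$. Finally $(Ph,h)=(f,h)\lesssim\|f\|_*\E$ by \eqref{mean}, whence $\E\lesssim\|f\|_*$.
\end{proof}

\section{Solving the equation up to twelve parameters}

In normal coordinates at a vertex of $(Y_N,N^2\bar g_N)$ the metric is $g_E+H_Y$, where
\begin{equation}\label{HY}
H_Y=-\frac\e3r^2\Rm(\cdot,\partial_r,\cdot,\partial_r)+O(\e^{3/2}r^3)
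\end{equation}
and $\Rm$ is the curvature of $\bar g_N$ at the vertex. Fix $R_0$ large and $r_0,\rho_0$ small. Define $M_N$ and a metric $g_1$ on it by setting, at each vertex,
\begin{align*}
g_1&=g_E+\chi(r/R_0)H_Y+\big(1-\chi(r/r_0N)\big)(g_Z-g_E),&&R_0\le r\le2r_0N,\\
g_1&=g_E+\chi(\rho/10m)H_Z+\big(1-\chi(\rho/\rho_0)\big)(g_K-g_E),&&10m\le\rho\le2\rho_0 .
\end{align*}
We take $g_1=N^2\bar g_N$ outside the first region, $g_1=g_Z$ between the two, and $g_1=g_K$ on the part $\rho\le10m$ of the Kerr manifold. Put $X_1=\e\chi(r/R_0)X_N$. All these objects are $\iota$-invariant, and so are all tensors considered below.

Extend $s$ to $M_N$ by $s=\rho$ on the Kerr parts and by a constant multiple of $N$ outside the charts. Let $w$ be comparable to $\rho^{-\beta}$ for $\rho\le\rho_0$, to $s^{-3/2}$ for $r\ge R_0$ and outside the charts, and to $1$ elsewhere. Let $\|h\|_2$ be the supremum over $x$ of $w^{-1}$ times the scale-invariant $C^{2,1/2}$ norm of $h$ on $B_x$. Define $\|f\|_0$ in the same way from $s^2w^{-1}$ and the $C^{0,1/2}$ norm.

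The error $E_1=\Ric(g_1)+\delta^*X_1-\e g_1$ equals $-\e g_1$ where $g_1$ is $g_Z$ or $g_K$, and vanishes outside the charts. In each gluing region, it comes from the cutoffs and from products of the two perturbations of $g_E$. It is $O(\e r^{-4})$ in the first region and $O(m\rho^{-2})$ in the second. Thus
\begin{equation}\label{err}
\|E_1\|_0\le C\e .
\end{equation}

At each vertex we have the tensors $k_1,k_2$, and we add
\[k_3=m^{-1-\beta}\big(1-\chi(\rho/5m)\big)\,o_K .\]
Let $\zeta_2$ be a rotation-invariant cutoff function which equals $1$ near the ring and is supported in a fixed tube around it, where $g_1=g_Z$. Put
\[o'=\delta^*(\zeta_2\n x^3),\qquad U=\n^*\n(\zeta_2\n x^3),\qquad\text{so that }Po'=\delta^*U .\]
Near the ring $U=0$ and $o'=\n^2x^3=\frac12T(e_3,DV^{-1})$. Hence $(o',k_1)=0$ and $(o',k_2)\approx n$. We write $\lambda U$ for the sum over the four vertices. For $g=g_1+h$ we solve
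\begin{equation}\label{eq}
2\Ric(g)+2\delta_g^*\Big(X_1+\e\lambda U-B_{g_1}h+\e\sum l_j(\e h)Z_j\Big)-2\e g=\sum\tau_ik_i,
\end{equation}
with $h$ orthogonal in $L^2$ to the twelve tensors $k_i$. Write the left side as
\[2E_1+2\e\lambda\,\delta^*U+\LL h+Q(h),\]
where $\LL$ is the linearization at $h=0$ for $\lambda=0$. Up to the term of finite rank, $\LL$ is $P+\n_{X_1}$ plus a term of order zero bounded by $C(|\Ric(g_1)|+\e)$. After undoing the rescaling, it converges to $\mathcal P$ away from the vertices.

\begin{lem}\label{lemlin}
For large $N$ and every $f$, there is a unique pair $(h,\tau)$ with $\LL h=f+\sum\tau_ik_i$ and $h\perp k_i$ for all $i$. It satisfies $\|h\|_2+|\tau|\lesssim\|f\|_0$.
\end{lem}

\begin{proof}
The problem has index zero, so it suffices to prove the estimate. Choose $R_1$ large and $r_1,\rho_1$ small, independently of $N$. On the necks $R_1\le r\le r_1N$ and $R_1m\le\rho\le\rho_1$, the operator $\LL$ is then close at scale $s$ to the flat Laplacian. The functions $r^{-3/2}$ on $\R^4$ and $\rho^{-\beta}$ on $\R^3$ are strictly superharmonic. By Kato's inequality and the maximum principle, on each neck
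\begin{equation}\label{neck}
\sup|h|/w\le\sup_{\text{boundary}}|h|/w+C\|f\|_0 .
\end{equation}
Let $A$ be the supremum of $|h|$ on the four regions $\{\rho\ge\rho_1,\ r\le R_1\}$. We claim that
\begin{equation}\label{claim}
\sup_{M_N}|h|/w+|\tau_3|\le C(A+\|f\|_0).
\end{equation}
Pairing the equation with $k_3$ gives $|\tau_3|\le C(\sup|h|/w+\|f\|_0)$. So if \eqref{claim} fails, there is a sequence with $N\to\infty$, $\sup|h|/w=1$ and $A+\|f\|_0\to0$. By \eqref{neck}, $|h|/w\ge1/2$ at some point with $r\ge r_1N$, or at some point with $\rho\le R_1m$.

In the first case, rescaled multiples of $h$ subconverge in the uniformizing charts to a nonzero solution of $\mathcal Ph=0$ on $Y$ minus the vertices. The limit is toric because the groups $\Gamma$ become dense. It is $O(r^{-3/2})$ at the vertices, so the singularities are removable. This contradicts the injectivity of $\mathcal P$.

In the second case we rescale by $1/m$. The limit is a nonzero tensor on the Kerr manifold with $Ph=\tau_3k_3$, $h=O(\rho^{-\beta})$ and $h\perp k_3$. Pairing with $o_K$ gives $\tau_3=0$. Lemma \ref{lemK} and $h\perp k_3$ then give $h=0$. This proves \eqref{claim}.

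Now put $\chi_1=\chi(N\rho)\big(1-\chi(r/N^{1/2})\big)$. On $\mathcal U$ we have $g_1-g_Z=O(1/N)$ at scale $s$, and $w\le C\bar w$. On the support of $d\chi_1$ we have $w\le CN^{-1/4}\bar w$. Hence, with $P$ taken for $g_Z$,
\begin{equation}\label{cut}
\|P(\chi_1h)-\chi_1\LL h\|_*\lesssim N^{-1/4}\|h\|_2 .
\end{equation}
Lemma \ref{lemZ} gives $A+|\tau_1|+|\tau_2|\lesssim\|f\|_0+N^{-1/4}\|h\|_2$. By \eqref{claim} and Schauder estimates, the same bound holds for $\|h\|_2+|\tau|$. For large $N$ the last term is absorbed.
\end{proof}

\noindent{\it Proof of Proposition \ref{pro1}.}
We have $\sup w\le CN^{2\beta}$, and the geometry of $g_1$ is controlled on the balls $B_x$. So for $\|h\|_2,\|h'\|_2\le\e N^{2\beta}$,
\[\|Q(h)-Q(h')\|_0\lesssim\e N^{4\beta}\|h-h'\|_2 .\]
By \eqref{err}, Lemma \ref{lemlin} and the contraction principle, \eqref{eq} has a unique solution in this ball. It satisfies
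\begin{equation}\label{size}
\|h\|_2\lesssim\e N^\beta,\qquad|Q(h)|\lesssim(\e N^\beta w/s)^2 .
\end{equation}
Regarding $l_j(\e h)$ and $\tau_i$ as constants, \eqref{eq} is a quasilinear elliptic system with smooth coefficients. So $h$ is smooth. For fixed $N$ all data depend smoothly on the parameters, and uniqueness shows that $\tau$ is continuous. \qed

\section{Existence}

We determine the signs of the $\tau_i$ on the faces of $\Pi_N$. The next three lemmas concern one vertex. They hold for large $N$, uniformly in the remaining parameters.

\begin{lem}\label{lemb}
As $N\to\infty$,
\[\frac{\tau_1(k_1,o)}{16\pi^2b^2\e}-\Big(\frac{c_0}{\sqrt{b^2+z^2}}-\kappa\Big)\longrightarrow0 .\]
In particular $\tau_1(k_1,o)$ is positive for $b=b_0/2$ and negative for $b=2b_0$.
\end{lem}

\begin{proof}
Pair \eqref{eq} with $\chi_1o$, using the metric $g_Z$. The right side gives $\tau_1(k_1,o)$. The term $\delta^*U$ gives zero because $o$ is divergence free. Since $Po=0$, the term $\LL h$ contributes only through $d\chi_1$ and $\LL-P$. Near the ring $\LL-P=-2\e$, and elsewhere on $\mathcal U$ it is $O(1/N)$ at scale $s$. So by \eqref{size} this term is $O(\e N^{-1/2})$. Since $|o|\lesssim1/s$ near the ring, the term $Q(h)$ is $\lesssim\e^2N^{1+2\beta}$. It remains to compute $2(E_1,\chi_1o)$.

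Let $H=g_1-g_Z$. On $\mathcal U$,
\[E_1=\Ric'(H)+\delta^*X_1-\e g_Z+O(m^2\rho^{-4}+\e^2r^2).\]
The remainder vanishes near the ring and contributes $O(\e^2N)$. The term $\e g_Z$ contributes zero. By \eqref{green}, the first two terms give averages of boundary integrals, taken where $\rho$ is of order $N^{-1}$ and where $r$ is of order $N^{1/2}$. In these integrals only the leading terms matter.

At the inner boundary, $H=\frac{2m}\rho(dy^2-d\mathsf t^2)$ and $BH=0$ to leading order. As $o$ is trace free, the integral is
\[\tfrac12n^2\int\langle\partial_\rho H,o\rangle=8\pi m\ell n^2\,o(e_0,e_0).\]
By \eqref{oq}, \eqref{ell} and $8\pi m/\ell\to c_0$, this is asymptotic to $8\pi^2b^2\e\,c_0/\sqrt{b^2+z^2}$.

At the outer boundary we use \eqref{oinf} and \eqref{HY}. The tensors $H$ and $o$ are homogeneous of degrees $2$ and $-4$. So the first two terms of \eqref{green} give
\[-3n^2\int r^{-1}\langle H,o\rangle=8\pi^2b^2\e\,\bar K .\]
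Further, $o(\cdot,\partial_r)=-4b^2r^{-4}dr$. The field $BH+X_1$ is linear, with divergence $\e(\frac23\Scal+\dv X_N)$. So the third term gives $-8\pi^2b^2\e(\frac16\Scal+\frac14\dv X_N)$. By \eqref{kappa} and Lemma \ref{lemorb}, the outer integral is asymptotic to $-8\pi^2b^2\e\kappa$.
\end{proof}

\begin{lem}\label{lemz}
If $|z|=b_0/2$, then $\tau_3$ and $z$ have opposite signs.
\end{lem}

\begin{proof}
Integrate \eqref{eq} against $(1-\chi(2\rho/\rho_0))\,o_K$, using the metric $g_K$. Recall that $|o_K|\le Cm\rho^{-2}$, and that the volume element is comparable to $\ell\rho^2d\rho$. On this region $\LL-P$ is $O(\rho)$ at scale $\rho$. By \eqref{size}, the terms $\LL h$ and $Q(h)$ contribute $\lesssim\e N^{6\beta}m\ell$.

Put $H=2\alpha\chi(\rho/10m)\,y^3d\mathsf t^2$. The expression $\Ric(\tilde g+H_Z)-\Ric(\tilde g)-\Ric'_{\tilde g}(2\alpha y^3d\mathsf t^2)$ is $O(1)$ by \eqref{fermi}, and it vanishes for $\tilde g=g_E$. Taking $\tilde g=g_K$ and using \eqref{kerr}, we get $E_1=\Ric'_{g_K}(H)+O(m/\rho)$. Also $\Ric'_{g_K}(H)=O(m\rho^{-2})$. So, up to an error $\lesssim m^2\ell$, the contribution of $E_1$ is the integral of $\langle\Ric'(H),o_K\rangle$ over the whole Kerr manifold.

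To leading order at infinity, \eqref{kerr} gives
\[o_K(\partial_{\mathsf t},\partial_{\mathsf t})=m\rho^{-2}\cos\vartheta,\qquad o_K(\partial_{y^3},\partial_\rho)=m\rho^{-2},\qquad BH=-\alpha\,\partial_{y^3}.\]
By \eqref{green} the integral equals $-\alpha m\ell\int_{S^2}(3\cos^2\vartheta+1)=-8\pi\alpha m\ell$. Since $\int\langle k_3,o_K\rangle>0$, and $\alpha$ has the sign of $z$ and is bounded away from zero, the lemma follows.
\end{proof}

\begin{lem}\label{leml}
If $|\lambda|=N^\beta$, then $\tau_2$ and $\lambda$ have the same sign.
\end{lem}

\begin{proof}
Put $\hat h=\chi_1h+2\e\lambda o'$. By \eqref{err}, \eqref{cut} and \eqref{size},
\[P\hat h=f+\tau_1k_1+\tau_2k_2,\qquad\|f\|_*\lesssim\e .\]
We have $(\hat h,k_1)=0$ and $|(\hat h,k_2)|\approx\e N^\beta n$. So the first assertion of Lemma \ref{lemZ} gives $(P\hat h,\hat h)\gtrsim\e^2N^{2\beta}$. On the other hand,
\[(P\hat h,\hat h)=2\e\lambda\tau_2(k_2,o')+(f,\chi_1h)+2\e\lambda(f,o').\]
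By \eqref{mean}, $|(f,\chi_1h)|\lesssim\e^2N^\beta$. On the support of $o'$ we have $f=2\e(g_Z+h)-Q(h)$ and $|o'|\lesssim1/s$. Hence $|(f,o')|\lesssim\e+\e^2N^{1+2\beta}\lesssim\e$. The last two terms are thus much smaller than the left side, and $\lambda\tau_2(k_2,o')>0$.
\end{proof}

\noindent{\it Proof of Proposition \ref{pro2}.}
The factor $(k_1,o)$ never vanishes. By Lemmas \ref{lemb}--\ref{leml}, each of the twelve components of $\tau$ has opposite signs on its own pair of opposite faces of $\Pi_N$. The Poincar\'e--Miranda theorem gives a zero. \qed

\medskip
\noindent{\it Proof of Theorem \ref{main}.}
At a zero of $\tau$, the metric $g_N=\e(g_1+h)$ solves \eqref{sol} for a smooth vector field. By \cite[Remark 3.2]{Pe} it is a gradient soliton. By Lemma \ref{lemorb} and \eqref{size}, $g_N$ converges in $C^2$ to $g_Y$ on compact subsets of the punctured uniformizing charts. Since $g_Y$ is not Einstein, neither is $g_N$ for large $N$. For small fixed $t>0$, the regions $r\le tN$ have $g_N$-volume $O(t^4N^{-2})$. Hence $N^2\vol(g_N)\to\vol(g_Y)$.

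It remains to find the topology. The toric surface $Y_N$ has $b^+=b^-=1$. Each $\bar Z$ has finite fundamental group and Euler characteristic $1$, so it is a rational homology ball. The manifold $M'_N$ obtained by inserting the four spaces $\bar Z$ therefore has $b^+=b^-=1$. The end of $\bar Z$ carries its fundamental group. So $\pi_1(M'_N)$ is generated by the loops $e_1,e_2$ of a free $T^2$-orbit. The element $S(2\pi/n)$ of $\Gamma$ becomes trivial in $\pi_1(\bar Z)$. It is $e_1$ at two vertices and $e_2$ at the other two. Thus $M'_N$ is simply connected.

The manifold $M_N$ is obtained from $M'_N$ by replacing four tubes $S^1\times B^3$ with $B^2\times S^2$. Each replacement preserves simple connectivity and the signature, and adds $2$ to the Euler characteristic. So $b^\pm(M_N)=5$. A K\"ahler solution of \eqref{sol} has positive first Chern class, and hence $b^+=1$ for the complex orientation. Therefore $g_N$ is not K\"ahler. \qed

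\medskip
\noindent{\it Proof of Corollary \ref{cor}.}
A closed four-dimensional solution of \eqref{sol} with $X=\n F$ satisfies (see \cite{Cao2})
\[\Scal=4-\Delta F>0,\qquad\Delta\Scal-\langle\n F,\n\Scal\rangle=2\Scal-2|\Ric|^2 .\]
Integrating gives $\int|\Ric|^2=\int(\frac12\Scal^2-4)$. Since $8\sigma_2=\frac13\Scal^2-|\Ric|^2$, we obtain
\[\int\sigma_2=\frac1{48}\int(24-\Scal^2).\]
On $Y$ we have $0<\Scal\le4+2c<6$ by \eqref{KC} and \eqref{c}, and the mean of $\Scal$ is $4$. So this integral is positive for $g_Y$.

By \eqref{err} and \eqref{size}, the scalar curvature of $g_1+h$ is $O(\e)$ plus a term of size $\lesssim\e N^\beta ws^{-2}$. The square of the latter has integral $\lesssim N^{-4+6\beta}$. As in the computation of the volume, it follows that $N^2\int\sigma_2(g_N)\to\int\sigma_2(g_Y)>0$. Chang, Gursky and Yang \cite{CGY1,CGY2} proved that a closed four-manifold with positive scalar curvature and $\int\sigma_2>0$ is conformal to one with positive scalar curvature and constant positive $\sigma_2$. This gives the last assertion. \qed

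\end{document}
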